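\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\e{\varepsilon}
\def\RR{{\mathbb R}}
\def\NN{{\mathbb N}}
\def\ZZ{{\mathbb Z}}
\def\TT{{\mathbb T}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cL{\mathcal{L}}
\def\cB{\mathcal{B}}
\def\ph{\varphi}
\def\vt{\vartheta}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\supp}{supp}
\newcommand{\nm}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[On decay and unique continuation]{On decay and unique continuation for semilinear wave equations: compactly supported periodic waves}
\author{Claude}
\date{Autonomous unpublished manuscript}


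\begin{abstract}
We show that an analytic defocusing nonlinearity can destroy the decay of damped waves, even for arbitrarily small smooth data. Let $f$ be any odd analytic function which is not linear, for instance $f(u)=u^3$. On every manifold of dimension at least two we construct a smooth Riemannian metric for which the equation $\partial_{tt}u-\Delta u+f(u)=0$ has non-zero smooth time-periodic solutions supported in a prescribed open set. On a torus, with support in a prescribed strip, the metric can be arbitrarily close to the flat one. Consequently, unique continuation across timelike hypersurfaces fails for the scalar cubic wave equation. Moreover, a damping acting on an open set need not stabilize this equation, although it stabilizes the linear one.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

This paper deals with the long-time behavior of semilinear damped wave equations
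\begin{equation}\label{damped}
\partial_{tt}u-\Delta_g u+b(x)\partial_t u+f(u)=0,\qquad t\ge0,\quad x\in\cM,
\end{equation}
on a compact connected Riemannian manifold $(\cM,g)$, with Dirichlet conditions if $\cM$ has a boundary. Here $b\ge0$, and the model nonlinearity is $f(u)=u+u^3$. In that case the energy satisfies
\[
\frac{d}{dt}\int_\cM\Bigl(\frac{|\partial_tu|^2+|\nabla u|^2+u^2}{2}+\frac{u^4}{4}\Bigr)
=-\int_\cM b\,|\partial_tu|^2 .
\]
The basic question is whether the energy of every solution tends to zero as soon as $b$ is positive on some open set.

This is an instance of the general problem of deciding which asymptotic properties of a $C_0$-semigroup survive a nonlinear perturbation. Linear growth can be suppressed by a nonlinearity that vanishes only slowly at the origin, see \cite{GTZ} and \cite{RS}. On the other hand, M\"uller, Schnaubelt and Tomilov proved in \cite{MST} that a \emph{compact} nonlinearity cannot suppress the growth coming from the essential spectrum, or from unboundedness of the resolvent on a vertical line. They obtained lower bounds for a dense set of initial values and applied them to \eqref{damped} in backward time. Here we study the opposite direction, namely whether linear \emph{decay} survives. The setting of \eqref{damped} looks very favorable. On a surface the cubic term is compact on the energy space, it is a polynomial vanishing to third order, and it does not produce energy.

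For $f(u)=u$ the answer is classical. If $b>0$ on an open set, then the energy of every solution tends to zero, see e.g.\ \cite{Haraux}. The rate is at least logarithmic for smooth data by \cite{Lebeau}. It is exponential if $b$ is continuous and the geometric control condition of \cite{BLR} holds, that is, if all rays enter $\{b>0\}$ within a fixed time. For defocusing nonlinearities, decay was proved in \cite{Zuazua} and \cite{DLZ} under stronger geometric assumptions. Joly and Laurent showed in \cite{JL} that geometric control suffices for analytic subcritical $f$, and in \cite{JL1} they treated several geometries with weak trapping. To our knowledge, the case of an arbitrary open damping region has remained open, even for the cubic equation and small smooth data.

A necessary condition for decay is the following unique continuation property: a global solution of
\begin{equation}\label{wave}
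\partial_{tt}u-\Delta_g u+f(u)=0
\end{equation}
which vanishes on an open subset of $\cM$ for all times is zero. For linear equations with coefficients analytic in time, unique continuation across timelike hypersurfaces is due to Tataru \cite{Tataru}, Robbiano and Zuily \cite{RZ}, and H\"ormander \cite{Hormander}. It fails for suitable smooth time-dependent potentials, see \cite{Kumano} and \cite{AB}. In those examples the potential is chosen after the solution, whereas in the cubic equation it has to be $u^2$. M\'etivier \cite{Metivier} disproved Holmgren's theorem for certain analytic nonlinear problems, but these are not of the form \eqref{wave}. Under geometric control, Laurent and Loyola \cite{LaLo} established unique continuation for \eqref{wave} with analytic subcritical $f$.

We show that both decay and unique continuation fail in general. We begin with the most important special case of our result.

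\begin{theorem}\label{main0}
Let $\cM$ be a compact connected smooth manifold of dimension $d\ge2$, with or without boundary. Let $0\le b\in C^\infty(\cM)$ be non-zero and vanish on a non-empty open set. Then there is a smooth Riemannian metric $g$ on $\cM$ with the following properties.
\begin{itemize}
\item[(i)] For $f(u)=u$, the energy of every finite energy solution of \eqref{damped} tends to zero.
\item[(ii)] For $f(u)=u+u^3$, equation \eqref{damped} has smooth real time-periodic solutions $u_k$, $k\in\NN$, of constant positive energy, such that $u_k\to0$ in $C^\infty$ as $k\to\infty$.
\end{itemize}
\end{theorem}

Part (i) is the classical fact recalled above and holds for every metric. Part (ii) follows from the next theorem, which is proved in Section~\ref{sec:exa}. Our standing assumption is
\begin{itemize}
\item[(A)] $f$ is real-valued, odd, and real analytic near $0$, and its Taylor series at $0$ is not linear.
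\end{itemize}
It covers $u^3$, $u^5$, $u+u^3$ and $\sin u$.

\begin{theorem}\label{main}
Assume {\rm(A)}. Let $\cM$ be a smooth manifold of dimension $d\ge2$, and let $\cO$ be a non-empty open subset of its interior. Then there exist a smooth Riemannian metric $g$ on $\cM$, pairwise disjoint compact sets $\mathcal C_k\subset\cO$, and non-zero real solutions $u_k\in C^\infty(\RR\times\cM)$ of \eqref{wave} such that
\[
u_k(t+\pi,x)=-u_k(t,x),\qquad \supp u_k\subset\RR\times\mathcal C_k,\qquad k\in\NN,
\]
and $u_k\to0$ in $C^\infty$. The metric can be prescribed outside $\cO$. If $\cM=\TT^d$ and $\cO=(-\delta,\delta)\times\TT^{d-1}$, then $g$ can be taken in any $C^\infty$-neighborhood of the flat metric.
\end{theorem}

Three features of these statements should be stressed.
\begin{itemize}
\item[(a)] The equation is scalar and autonomous, and the nonlinearity is given in advance. Only the metric is constructed, and it is smooth and independent of time.
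\item[(b)] The geometric hypotheses in \cite{JL}, \cite{JL1} and \cite{LaLo} cannot simply be dropped, and no smallness or $C^\infty$-regularity of the data can replace them.
\item[(c)] The condition on $b$ in Theorem~\ref{main0} is optimal. If $\{b>0\}$ is dense, then every solution of constant energy is stationary.
\end{itemize}

Our solutions are rotating waves on a thin cylinder. The metric has infinitely many stable closed geodesics, grouped in blocks which accumulate at the boundary of the support. Each of these geodesics carries a wave of very high frequency and very small amplitude. A barrier behind each block removes almost all of the high harmonics. The low harmonics pass through the barrier, and we cancel them by the nonlinear interaction of the trapped waves. This mechanism is explained further in Section~\ref{sec:warmup}.

Sections~\ref{prelim} and \ref{sec:app} contain the tools. In Section~\ref{sec:lin} we define the coefficient which determines the metric and prove the linear estimates. The nonlinear problem is solved in Section~\ref{sec:nonlin}. Section~\ref{sec:exa} contains the proofs of the two theorems above and further applications.

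We write $\TT=\RR/2\pi\ZZ$. All function spaces are real. Convergence in $C^\infty$ means uniform convergence of all derivatives. The letters $c$ and $C$ denote positive constants which may change from line to line. Unless stated otherwise, they depend only on $f$ and on fixed cut-off functions.

\section{Preliminaries: a toolkit for localizing waves}\label{prelim}

By (A), we can write
\[
f(u)=mu+\sum_{l\ge P,\ l\text{ odd}}c_lu^l,\qquad c_P\ne0,\quad |c_l|\le C^l,
\]
near $0$, with an odd integer $P\ge3$. The reader may keep in mind the case $m=0$ and $P=3$.

\subsection{Rotating waves}

Fix $a>0$ so small that, for every even $W\in C([-a,a])$ with $\|W\|_\infty\le1/32$, the problem
\[
p''=m(Wp-p^{-3}),\qquad p(0)=1,\quad p'(0)=0,
\]
has a solution on $[-a,a]$ with $1/2\le p\le2$. This solution is even and depends continuously on $W$ in the uniform norm. If $W$ stays in a bounded subset of $C^\infty$, then so does $p$. For $m=0$ we simply have $p=1$. Put $\rho=1-p^4W\in[1/2,3/2]$ and
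\begin{equation}\label{defN}
\cN_W(y,U)=\sum_{l\ge P,\ l\text{ odd}}\gamma_l(y)U^l,\qquad \gamma_l=c_l\,\rho\,p^{-l-3}.
\end{equation}
Thus $|\gamma_l|\le C^l$, and $\gamma_P$ has the sign of $c_P$ with $c\le|\gamma_P|\le C$. We will solve the \emph{reduced equation}
\begin{equation}\label{reduced}
\cL U+\cN_W(y,U)=0,\qquad \cL=-\partial_{yy}-W(y)\partial_{ss},\qquad (y,s)\in(-a,a)\times\TT .
\end{equation}

\begin{lemma}\label{lem:red}
Let $W$ be smooth and let $U$ be a sufficiently small smooth solution of \eqref{reduced}. Introduce the variable $r=\int_0^yp^{-2}$. Then
\[
u(t,r,\theta)=U(y,\theta-t)/p(y)
\]
solves \eqref{wave} for the metric $g=\rho\,(dr^2+d\theta^2)$, $\theta\in\TT$.
\end{lemma}

\begin{proof}
Since $\partial_r=p^2\partial_y$ and $p''=-m\rho p^{-3}$, we have
\[
\partial_{rr}u=p^3\partial_{yy}U-p^2p''U=p^3\partial_{yy}U+m\rho u .
\]
Also $\rho\,\partial_{tt}u-\partial_{\theta\theta}u=-p^3W\partial_{ss}U$. As $\Delta_g=\rho^{-1}(\partial_{rr}+\partial_{\theta\theta})$, we obtain
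\[
\rho\bigl(\partial_{tt}u-\Delta_gu+f(u)\bigr)=p^3\cL U+\rho\,(f(u)-mu)=p^3\bigl(\cL U+\cN_W(y,U)\bigr).\qedhere
\]
\end{proof}

On functions of the form $v(y)\cos ns$, the operator $\cL$ acts as
\[
H_n=-\partial_{yy}+n^2W(y).
\]

\subsection{A well with only one rational resonance}

For $\mu>0$ consider the P\"oschl--Teller operator
\[
T_\mu=-\partial_{zz}+\mu^2(1-4\sech^2z)\qquad\text{on }L^2(\RR).
\]
Define $\alpha>0$ by $\alpha(\alpha+1)=4\mu^2$. The spectrum of $T_\mu$ consists of $[\mu^2,\infty)$ and the simple eigenvalues $E_j=\mu^2-(\alpha-j)^2$, where $j$ runs through the integers with $0\le j<\alpha$. See \cite[\S23, Problem 5]{LL}. For $\mu=1/3$ the kernel is spanned by $(\cosh z)^{-1/3}$. The constant $4$ was chosen for the sake of the next lemma, which removes all small divisors from our problem.

\begin{lemma}\label{lem:gap}
If $\mu\ne1/3$ is positive and rational, then $T_\mu$ has trivial kernel. Moreover, for each $\mu_0>0$ there is $c=c(\mu_0)>0$ with the following property. Let $k,n\in\NN$, with $k$ odd and $\mu=n/(3k)\ge\mu_0$. Then $T_\mu$ has no spectrum in
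\[
(-c\mu k^{-3},\,c\mu k^{-3}),
\]
except for the simple eigenvalue $0$ when $n=k$.
\end{lemma}

\begin{proof}
Put
\[
\Delta_j=(\mu+j)(\mu+j+1)-4\mu^2=\bigl(j+\tfrac12-\mu\bigr)\bigl(j+\tfrac12+3\mu\bigr)-\tfrac14 .
\]
Then $\Delta_j=(\mu+j-\alpha)(\mu+j+\alpha+1)$. Since $j<\alpha<2\mu$, it follows that
\[
|E_j|=|\Delta_j|\,\frac{\mu+\alpha-j}{\mu+j+\alpha+1}\ge\frac{\mu}{5\mu+1}\,|\Delta_j| .
\]
As a polynomial in $\mu$, the expression $\Delta_j$ has integer coefficients and discriminant $4(2j+1)^2-3$. This is a square only for $j=0$. Hence $\Delta_j\ne0$ for rational $\mu>0$, unless $j=0$ and $\mu=1/3$. This proves the first claim.

Let $\mu=n/(3k)$ and $\Delta_j\ne0$. Then $|\Delta_j|\ge(3k)^{-2}$, which is sufficient if $\mu\le k$. Since $3k$ is odd, we also have $|j+\frac12-\mu|\ge(6k)^{-1}$. For $\mu\ge k$ this gives $|\Delta_j|\ge\frac{\mu}{2k}-\frac14\ge\frac{\mu}{4k}$. Finally, the essential spectrum starts at $\mu^2\ge\mu_0\mu$.
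\end{proof}

\subsection{Pairs of wells}

Fix $\eta\in C_c^\infty((-2,2))$ and $0\ne\vt\in C_c^\infty((1,2))$, both with values in $[0,1]$, such that $\eta=1$ on $[-1,1]$. For a large integer $i$ let $R=i^4$ and $D=i^5$. We define the truncated well
\begin{equation}\label{well}
q_{\kappa,\tau}(x)=-4\eta(x/R)\sech^2(3\kappa x)+\tau\,\vt(\kappa x),\qquad 1\le\kappa\le P .
\end{equation}
The small parameter $\tau$ will be used to tune the resonance. It acts only where $1+q_{\kappa,\tau}$ is positive, and for this reason it will not disturb the high frequencies.

\begin{proposition}\label{prop:pair}
Let $i$ be large, $1\le\kappa_1\le1+1/D$ and $|\kappa_2-(P-1)|\le1/D$. Set $x_1=0$ and $x_2=D$. Then there are $\tau_1,\tau_2\in[-e^{-R},e^{-R}]$ and solutions $\phi_1,\phi_2$ of
\[
\phi_j''=\kappa_j^2\bigl(1+q_{\kappa_1,\tau_1}(x-x_1)+q_{\kappa_2,\tau_2}(x-x_2)\bigr)\phi_j,\qquad x\in\RR,
\]
with the following properties.
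\begin{itemize}
\item[(i)] $|\phi_j(x)|+|\phi_j'(x)|\le Ce^{-\kappa_j|x-x_j|}$ for all $x\in\RR$.
\item[(ii)] $\phi_j(x)\ge ce^{-\kappa_j|x-x_j|}$ if $|x-x_j|\le2$ or $3R\le x\le D-3R$.
\item[(iii)] Let $C_0\ge1$, and let $i$ be large depending on $C_0$. If $\varpi$ is measurable, $0\le\varpi\le C_0$ on $\RR$ and $\varpi\ge1/C_0$ on $[0,D]$, then
\[
e^{-PD}\le\int_\RR\varpi\,\phi_1^{P-1}\phi_2\,dx\le1 .
\]
\end{itemize}
\end{proposition}

The proof uses only Jost solutions and is postponed to the appendix.

\subsection{Cosine series}

Let $\omega(n)=\exp(\log^2(n+3))$ for $n\ge0$. This weight grows faster than every power of $n$. Its logarithm is positive, increasing and concave, so that $\omega(|n\pm n'|)\le\omega(n)\omega(n')$. For a space $Y$ of functions of $y$ we put
\[
\nm{v}_Y=\sum_{n\ge0}\omega(n)\|v_n\|_Y,\qquad v=\sum_{n\ge0}v_n(y)\cos ns .
\]
For $Y=L^\infty(J)$ this norm is submultiplicative, and so is the norm with $\omega$ replaced by $1$. If $v$ contains only odd frequencies $n$, then the same holds for its odd powers. All series below contain only odd frequencies.

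\section{Warm-up: initial observations and comments}\label{sec:warmup}

\subsection{The nonlinearity is indispensable}

If $\cN_W=0$, then each Fourier coefficient of a solution to \eqref{reduced} satisfies a linear ordinary differential equation. It thus cannot vanish on an interval without being zero. In a compactly supported solution, every harmonic that occurs must therefore be switched off by the other harmonics.

\subsection{The coefficient must have wells}

Suppose that $W\ge0$ and $U\cN_W(y,U)\ge0$, and let $U$ be a compactly supported solution. Multiplying \eqref{reduced} by $U$ and integrating, we find $U=0$. So in the defocusing case $W$ has to be negative somewhere. Then $\rho$ has a local maximum, and the metric has a closed geodesic which traps rays.

\subsection{Two fast waves cancel a slow one}

Across an interval of length $L$ on which $W=\beta^2$, the harmonic $n$ can decay by the factor $e^{-n\beta L}$. Near the boundary of the support both $\beta$ and $L$ have to be small, so that a finite but large number of harmonics is hardly affected. To remove such a harmonic $n$, we use two neighboring wells which carry waves of frequencies $k\gg n$ and $(P-1)k-n$. The $P$-th power of their sum contains the frequency $n$. Its other frequencies are so large that the next barrier takes care of them.

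Several ingredients here are classical. Passing from one frequency to the next on a sequence of shrinking layers is the scheme of the linear non-uniqueness examples in \cite{Plis}, \cite{Kumano} and \cite{CJS}. Accumulating traps were used for rough linear equations in \cite{CZ}. Cancelling a slow error by products of fast oscillations is the principle of convex integration, see e.g.\ \cite{DS}. Avoiding small divisors by a rationality condition is familiar from the theory of periodic vibrations, see e.g.\ \cite{Rabinowitz}. No result of these papers is needed below.

\section{The coefficient and linear estimates}\label{sec:lin}

\subsection{Scales}

Let $i_0$ be a large integer. For $i\ge i_0$ we use $R_i=i^4$, $D_i=i^5$ and
\begin{gather*}
\e_i=\exp(-2^i),\qquad N_i=2^{2i^2},\qquad K_i=2^{i^3},\qquad S_i=4^i,\\
\ell_i=2^{-3i^2},\qquad \lambda_i=(K_i\ell_i)^{-1},\qquad \beta_i=2^{-i^2}.
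\end{gather*}
In the $i$-th block, the trapped waves have amplitude about $\e_i$, frequency about $K_i$ and width about $\ell_i$. They cancel the frequencies up to $N_i$. Note that $\e_{i+1}=\e_i^2$. We drop the index $i$ when it is fixed.

We write $X\preceq Y$ if $X\le e^{Ci^6}Y$, and we denote by $O_*(Y)$ a quantity whose modulus is $\preceq Y$. The constant $C$ is independent of $i$, $i_0$, the frequency $n$ and all parameters introduced below. For each fixed $\delta>0$ we have $e^{Ci^6}\e_i^\delta\to0$. We always take $i_0$ so large that the inequalities claimed for large $i$ hold for all $i\ge i_0$.

\subsection{Definition of the coefficient}

Put $y_*=2^{-i_0}<a$ and
\[
y_i(t)=y_*-2^{-i}+t\,2^{-i-4},\qquad 0\le t\le8 .
\]
Then $y_{i_0}(0)=0$ and $y_i(8)=y_{i+1}(0)$. Define $W^0$ on $[0,y_*)$ by
\[
W^0=\lambda_i^2\quad\text{on }[y_i(0),y_i(3)],\qquad W^0=\beta_i^2\quad\text{on }[y_i(4),y_i(7)].
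\]
On the remaining intervals we interpolate by rescaled copies of a fixed smooth monotone step function.

Next we insert $N=N_i$ pairs of wells into the $i$-th block. We use the variable $x=(y-y_i(1))/\ell$. For $h=1,\dots,N$ let $n_h$ be the odd element of $\{h-1,h\}$. Thus each odd $n\le N$ occurs exactly twice, for $h=n$ and $h=n+1$. Set
\begin{gather*}
k_{h,1}=K+1+2Nh,\qquad k_{h,2}=(P-1)k_{h,1}-n_h,\\
x_{h,1}=4hS,\qquad x_{h,2}=4hS+D .
\end{gather*}
We write $j$ for an index $(h,1)$ or $(h,2)$, and $j^*$ for the other index with the same $h$. The numbers $k_j$ are pairwise distinct odd integers in $[K,PK]$. We call them the \emph{resonant frequencies} of the block.

The numbers $\kappa_j=k_j/K$ satisfy the assumptions of Proposition~\ref{prop:pair} for each $h$. After a translation by $4hS$, that proposition provides numbers $\tau_j$ and functions $\phi_j$. Put
\[
\ph_j=\eta\Bigl(\frac{x-4hS}{S}\Bigr)\phi_j,\qquad \vt_j=\vt\bigl(\kappa_j(x-x_j)\bigr).
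\]
The functions $\ph_j$ of different pairs have disjoint supports. These supports lie in $(y_i(1),y_i(2))$, because $(4N+2)S\ell<2^{-i-4}$.

A family $\sigma=(\sigma_{i,j})$ of real numbers is called \emph{admissible} if
\begin{equation}\label{adm}
|\sigma_{i,j}|\le\e_i^{P-5/4}\qquad\text{for all }i\text{ and }j.
\end{equation}
For admissible $\sigma$ we define
\begin{equation}\label{defW}
W=W^0+\lambda_i^2\sum_jq_{\kappa_j,\tau_j+\sigma_j}(x-x_j)\qquad\text{on }[y_i(0),y_i(8)].
\end{equation}
We extend $W$ by zero to $y\ge y_*$ and then evenly to $\RR$. On the $i$-th block we have
\[
|W^{(l)}|\le C_l\bigl(\beta_i^22^{li}+\lambda_i^2\ell_i^{-l}\bigr),\qquad l\ge0,
\]
and the right-hand side tends to zero as $i\to\infty$. Also, $W$ is constant near $0$. Hence $W\in C^\infty(\RR)$, and $W\to0$ in $C^\infty$ as $i_0\to\infty$, uniformly in $\sigma$.

By Proposition~\ref{prop:pair},
\begin{equation}\label{quasi}
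H_{k_j}\ph_j=\ell^{-2}\kappa_j^2(\sigma_j\vt_j+\sigma_{j^*}\vt_{j^*})\ph_j+r_j,\qquad \|r_j\|_{L^2}\preceq e^{-S/2}\le\e^{P},
\end{equation}
where $r_j$ comes from the cut-off. In particular,
\begin{equation}\label{quasi2}
\|H_{k_j}\ph_j\|_{L^2}\preceq\e^{P-5/4},\qquad 1\preceq\|\ph_j\|_{L^2}\le1 .
\end{equation}

\subsection{The linear problem for one block}

We introduce the intervals
\[
J_i=[y_{i-1}(3),y_i(3)],\qquad I_i=[y_{i-1}(2),y_i(7)],\qquad Z_i=[y_i(6),y_i(7)].
\]
For $i=i_0$ the left endpoints of $J_i$ and $I_i$ are replaced by $0$. The intervals $J_i$ tile $[0,y_*)$. The interval $I_i$ contains only the wells of the $i$-th block, and $W^0\ge\lambda_i^2$ on $I_i$. We regard $H_n$ as a self-adjoint operator on $L^2(I_i)$ with Neumann boundary conditions. It has compact resolvent.

\begin{lemma}\label{lem:res}
Let $\sigma$ be admissible and $n\in\NN$. If $n$ is not a resonant frequency of the $i$-th block, then
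\begin{equation}\label{res}
\|v\|_{H^1(I_i)}\preceq\|H_nv\|_{L^2(I_i)},\qquad v\in D(H_n).
\end{equation}
If $n$ is resonant, then \eqref{res} holds for all $v$ in a subspace of $D(H_n)$ of codimension at most one.
\end{lemma}

\begin{proof}
We work in the variable $x$, which changes norms only by powers of $\ell$. Put $\nu=n/K$ and $Q=W/\lambda^2$. Then $\ell^2H_n=-\partial_{xx}+\nu^2Q$. Let $F=\ell^2H_nv$, and write $\|\cdot\|$ for the $L^2$-norm.

First let $\nu\le1/10$. The $j$-th well is supported in $Y_j=[x_j-2R,x_j+2R]$ and has $L^1$-norm at most $3$. The intervals $Y_j$ are disjoint, and
\[
\sup_{Y_j}v^2\le\Bigl(\frac1{4R}+\frac1{12}\Bigr)\int_{Y_j}v^2+12\int_{Y_j}(v')^2 .
\]
It follows that $\int Fv\ge\frac12\|v'\|^2+\frac12\nu^2\|v\|^2$. Since $\nu\ge1/K$, this implies \eqref{res}.

Now let $\nu\ge1/10$. Denote by $\delta(x)$ the distance from $x$ to the union of the intervals $\{3\kappa_j|x-x_j|\le2\}$. We have $Q\ge-3$ everywhere, and $Q\ge1/2$ where $\delta>0$, since $4\sech^22<0.3$. For $t>0$ put
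\[
\mathsf w=\exp\bigl(\tfrac\nu2(\min\{\delta,t\}-t)\bigr)\le1 .
\]
Integration by parts gives
\[
\int\mathsf w^2Fv=\|(\mathsf wv)'\|^2+\int\bigl(\nu^2Q\mathsf w^2-(\mathsf w')^2\bigr)v^2 .
\]
Here $|\mathsf w'|\le\nu\mathsf w/2$, and $\mathsf w=e^{-\nu t/2}$ where $\delta=0$. Therefore
\[
\|(\mathsf wv)'\|^2+\tfrac14\nu^2\|\mathsf wv\|^2\le\|F\|\,\|\mathsf wv\|+4\nu^2e^{-\nu t}\|v\|^2,
\]
and hence
\begin{equation}\label{agmon}
\nu\|v'\|_{L^2(\delta\ge t)}+\nu^2\|v\|_{L^2(\delta\ge t)}\le C\|F\|+C\nu^2e^{-\nu t/2}\|v\| .
\end{equation}
We use this twice. On $\supp\vt_j$ we have $\delta\ge1/(3P)$, so that
\begin{equation}\label{agmon1}
\nu^2\|\vt_jv\|\le C\|F\|+C\|v\| .
\end{equation}
The choice $t=R/4$ yields
\begin{equation}\label{agmon2}
\|v'\|_{L^2(\delta\ge R/4)}+\nu\|v\|_{L^2(\delta\ge R/4)}\le C\|F\|+Ce^{-R/100}\|v\| .
\end{equation}

Let $\eta_j=\eta(2(x-x_j)/R)$ and $v_j=\eta_jv$. The truncation in \eqref{well} is not active on $\supp\eta_j$. Thus, on the whole line,
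\begin{multline*}
-v_j''+\nu^2\bigl(1-4\sech^2(3\kappa_j(x-x_j))\bigr)v_j\\
=\eta_jF-2\eta_j'v'-\eta_j''v-\nu^2(\tau_j+\sigma_j)\vt_jv .
\end{multline*}
Since $|\tau_j+\sigma_j|\le2e^{-R}$, estimates \eqref{agmon1} and \eqref{agmon2} bound the norm of the right-hand side by $C\|F\|+Ce^{-R/100}\|v\|$. In the variable $z=3\kappa_j(x-x_j)$, the operator on the left is $9\kappa_j^2T_\mu$ with $\mu=n/(3k_j)\ge1/(30P)$. For $n\ne k_j$, Lemma~\ref{lem:gap} thus gives
\[
\nu\|v_j\|\le CK^3\bigl(\|F\|+e^{-R/100}\|v\|\bigr).
\]
For $n=k_j$ the same is true if $v_j$ is orthogonal to the kernel of $T_{1/3}$. This is one linear condition on $v$, and it occurs for at most one $j$.

We sum over the $2N$ wells and add \eqref{agmon2} to arrive at
\[
\nu\|v\|\le CNK^3\bigl(\|F\|+e^{-R/100}\|v\|\bigr).
\]
As $NK^3e^{-R/100}\to0$, the last term can be absorbed. Finally, we have $\|v'\|^2\le\|F\|\,\|v\|+3\nu^2\|v\|^2$, and \eqref{res} follows.
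\end{proof}

For $n\le N_i$, let $\psi_n$ be the solution of $-\psi''+n^2W\psi=0$ which is positive and has zero derivative at the left endpoint of $I_i$. Up to $y_i(0)$ we have $W>0$, so $\psi_n$ is positive and non-decreasing there. Its tangent line at $y_i(0)$ is thus positive and non-decreasing to the right of this point. We normalize $\psi_n$ so that this line takes the value $1$ at $y_i(1)$. On $[y_i(0),y_i(3)]$ we have $|n^2W|\le1$, and the length of this interval tends to zero. Hence the quotient of $\psi_n$ by the tangent line is $1+o(1)$ there. We conclude that
\begin{equation}\label{psi}
0<\psi_n\le4\quad\text{on }J_i,\qquad \psi_n\ge1/2\quad\text{on }[y_i(1),y_i(2)].
\end{equation}

The next proposition collects what we need from the linear theory. Functions in $L^2(J_i)$ are extended by zero to $I_i$.

\begin{proposition}\label{prop:lin}
For admissible $\sigma$ and odd $n$ there are bounded linear operators $G_{i,n}:L^2(J_i)\to H^2(I_i)$, depending continuously on $(\sigma_{i,j})_j$, such that $w=G_{i,n}F$ satisfies the Neumann conditions and
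\begin{equation}\label{Gbound}
\|w\|_{H^1(I_i)}\preceq\|F\|_{L^2},\qquad \|w\|_{H^1(Z_i)}\le\e_i^{3P}\|F\|_{L^2}.
\end{equation}
Moreover, $H_nw=F$ on $I_i$ in each of the following cases:
\begin{itemize}
\item[(a)] $n>N_i$ is not resonant;
\item[(b)] $n\le N_i$ and $\int\psi_nF\,dy=0$;
\item[(c)] $n=k_j$ and $\int(F\ph_j-wH_n\ph_j)\,dy=0$.
\end{itemize}
\end{proposition}

\begin{proof}
If $n>N$ is not resonant, we put $w=H_n^{-1}F$ and use Lemma~\ref{lem:res}.

If $n\le N$, we subtract from $F$ a multiple of the indicator function of $[y_i(1),y_i(2)]$, so that the result $\widetilde F$ satisfies $\int\psi_n\widetilde F=0$. By \eqref{psi}, $\|\widetilde F\|_{L^2}\preceq\|F\|_{L^2}$. Put $w=H_n^{-1}\widetilde F$. The Wronskian $w'\psi_n-w\psi_n'$ vanishes at the left endpoint of $I_i$ and has derivative $-\psi_n\widetilde F$. It therefore vanishes for $y\ge y_i(3)$, so that $w$ is a multiple of $\psi_n$ there. Since $H_n$ is injective, $\psi_n$ violates the Neumann condition at the right endpoint. Hence $w=0$ for $y\ge y_i(3)$, and \eqref{Gbound} holds.

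Let $n=k_j$. By Lemma~\ref{lem:res} there is a number $E\succeq1$ such that $H_n$ has at most one eigenvalue in $(-2E,2E)$, counted with multiplicity. Let $\Pi$ be the orthogonal projection onto $\RR\ph_j$. By \eqref{quasi2}, the self-adjoint operator $\widetilde H=(1-\Pi)H_n(1-\Pi)$ differs from $H_n$ by an operator of norm less than $E$. So $\widetilde H$ has at most one eigenvalue in $(-E,E)$. This is the eigenvalue $0$ with eigenfunction $\ph_j$. Consequently there is a unique $w\perp\ph_j$ with $\widetilde Hw=(1-\Pi)F$, and $\|w\|_{L^2}\preceq\|F\|_{L^2}$. We then have
\[
H_nw=F-t\ph_j,\qquad t\,\|\ph_j\|_{L^2}^2=\int(F\ph_j-wH_n\ph_j)\,dy .
\]
Multiplying the equation by $w$ and using $n\le PK$, we obtain the first estimate in \eqref{Gbound}.

It remains to prove the second estimate for $n>N$. In this case $w$ is a multiple of $\cosh(n\beta_i(y_i(7)-y))$ on $[y_i(4),y_i(7)]$. Comparing $Z_i$ with $[y_i(4),y_i(5)]$, we find
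\[
\|w\|_{H^1(Z_i)}\le\frac{\|w\|_{H^1(I_i)}}{\cosh(n\beta_i2^{-i-3})}\le2\exp\bigl(-2^{i^2-i-3}\bigr)\|w\|_{H^1(I_i)} .
\]
The factor on the right is less than $\e_i^{3P+1}$ for large $i$.
\end{proof}

\section{Compactly supported solutions of the reduced equation}\label{sec:nonlin}

We now determine the parameters $\sigma$, the amplitudes of the trapped waves, and a correction term by a single fixed point argument.

\begin{theorem}\label{thm:red}
For every sufficiently large $i_0$ there are an admissible $\sigma$ and a function $U\in C^\infty(\RR\times\TT)$ with the following properties.
\begin{itemize}
\item[(i)] $U$ solves \eqref{reduced} with $W$ given by \eqref{defW}, and $U(y,s+\pi)=-U(y,s)$.
\item[(ii)] $U=0$ for $|y|\ge y_*$, and $\{y_*\}\times\TT\subset\supp U$.
\item[(iii)] $U\to0$ in $C^\infty$ as $i_0\to\infty$.
\end{itemize}
\end{theorem}

\begin{proof}
\emph{Step 1. The unknowns.} Let $\cB$ be the set of triples $(\sigma,\zeta,w)$ such that
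\begin{itemize}
\item $\sigma$ is admissible;
\item $\zeta=(\zeta_{i,n})$, where $i\ge i_0$, $n\le N_i$ is odd, and $1/2\le\zeta_{i,n}\le3/2$;
\item $w=(w_i)_{i\ge i_0}$, where $w_i=\sum_{n\text{ odd}}w_{i,n}(y)\cos ns$ satisfies
\begin{equation}\label{ball}
\nm{w_i}_{H^1(I_i)}\le\e_i^{P-1/2},\qquad \nm{w_i}_{H^1(Z_i)}\le\e_i^{3P}.
\end{equation}
\end{itemize}
We use the topology of convergence of each of the coordinates $\sigma_{i,j}\in\RR$, $\zeta_{i,n}\in\RR$ and $w_{i,n}\in H^1(I_i)$. Then $\cB$ is a non-empty closed convex subset of a Fr\'echet space.

Fix a point of $\cB$. It determines $W$, and hence $\gamma_l$ and $\psi_n$. For the $h$-th pair of the $i$-th block put
\[
\Phi_h=\ph_{h,1}\cos k_{h,1}s+\ph_{h,2}\cos k_{h,2}s .
\]
The frequencies of $\Phi_h^P$ are of the form
\[
|l_1k_{h,1}+l_2k_{h,2}|=\bigl|(l_1+(P-1)l_2)k_{h,1}-l_2n_h\bigr|
\]
with integers $l_1,l_2$ such that $|l_1|+|l_2|\le P$ and $l_1+l_2$ is odd. They exceed $N$ unless $(l_1,l_2)=\pm(P-1,-1)$. So the only term of $\Phi_h^P$ with frequency at most $N$ is
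\begin{equation}\label{low}
P\,2^{1-P}\ph_{h,1}^{P-1}\ph_{h,2}\cos n_hs .
\end{equation}
Set
\[
\Gamma_h=P\,2^{1-P}\int\psi_{n_h}\gamma_P\,\ph_{h,1}^{P-1}\ph_{h,2}\,dy .
\]
By \eqref{psi} and Proposition~\ref{prop:pair}(iii), we have $1\preceq|\Gamma_h|\le1$. For odd $n\le N$ we define the real amplitudes $\xi_n$ and $\xi_{n+1}$ by
\begin{equation}\label{xi}
\xi_n^P\,\Gamma_n=\e^P\zeta_{i,n},\qquad \xi_{n+1}^P\Gamma_{n+1}=-\e^P .
\end{equation}
This is possible since $P$ is odd, and $\e\preceq|\xi_h|\preceq\e$ for all $h$. We use two pairs for each $n$ precisely to keep the amplitudes away from zero. Let
\[
V_i=\sum_{h=1}^{N_i}\xi_h\Phi_h .
\]
Since $\omega(PK)\preceq1$, we have $\nm{V_i}_{L^\infty}\preceq\e_i$.

\smallskip
\emph{Step 2. Gluing the blocks.} Choose smooth functions $\chi_i:[0,y_*)\to[0,1]$ supported in $I_i$ such that $\chi_i=1$ on $J_i\cup[y_i(3),y_i(6)]$ and $|\chi_i'|+|\chi_i''|\le C4^i$. Put
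\begin{equation}\label{defU}
U=\sum_{i\ge i_0}(V_i+\chi_iw_i)\qquad\text{on }[0,y_*)\times\TT .
\end{equation}
Let $C_iw_i=2\chi_i'\partial_yw_i+\chi_i''w_i$, so that $\cL(\chi_iw_i)=\chi_i\cL w_i-C_iw_i$. On $J_i\times\TT$ we define
\[
F_i=-\cL V_i-\cN_W(y,U)+C_{i-1}w_{i-1}+C_{i+1}w_{i+1},
\]
where terms with index $i_0-1$ are omitted. We extend $F_i$ by zero and denote its Fourier coefficients by $F_{i,n}$. If
\begin{equation}\label{system}
H_nw_{i,n}=F_{i,n}\quad\text{on }I_i\qquad\text{for all }i\ge i_0\text{ and odd }n,
\end{equation}
then $U$ solves \eqref{reduced} on $(0,y_*)\times\TT$, frequency by frequency. Indeed, on $J_i$ we then have $\cL U=\cL V_i+F_i-C_{i-1}w_{i-1}-C_{i+1}w_{i+1}$.

We claim that, for every point of $\cB$,
\begin{equation}\label{Fi}
F_i=-\cL V_i-\gamma_P\sum_h\xi_h^P\Phi_h^P+\mathcal R_i,\qquad \nm{\mathcal R_i}_{L^2(J_i)}\preceq\e_i^{P+3/4}.
\end{equation}
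To see this, we use that $\|v\|_{L^\infty(I_i)}\preceq\|v\|_{H^1(I_i)}$ and that $\nm{\cdot}_{L^\infty}$ is submultiplicative.

On $[y_i(1),y_i(2)]$ we have $U=V_i+w_i$ and $V_i^P=\sum_h\xi_h^P\Phi_h^P$. There the norm of $\cN_W(y,U)-\gamma_PV_i^P$ is $\preceq\e_i^{2P-3/2}+\e_i^{P+2}$.

On the rest of $J_i$ we have $V_i=0$, and the norm of $U$ is $\preceq\e_{i-1}^{P-1/2}\le\e_i^{5/4}$. There the norm of $\cN_W(y,U)$ is $\preceq\e_i^{5P/4}$.

Inside $J_i$, the function $\chi_{i-1}'$ is supported in $Z_{i-1}$. By \eqref{ball}, the two commutator terms thus have norms $\preceq\e_{i-1}^{3P}=\e_i^{3P/2}$ and $\preceq\e_{i+1}^{P-1/2}=\e_i^{2P-1}$. Since $P\ge3$, all these exponents are at least $P+3/4$, and \eqref{Fi} follows.

The same bounds, together with \eqref{quasi2}, show that
\begin{equation}\label{sizes}
\nm{U}_{L^\infty(J_i)}\preceq\e_i,\qquad \nm{F_i}_{L^2(J_i)}\preceq\e_i^{P-1/4}.
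\end{equation}

\smallskip
\emph{Step 3. A map of $\cB$ into itself.} For $j=(h,1)$ or $j=(h,2)$ we write $\xi_j=\xi_h$ and
\[
B_j=\ell^{-2}\kappa_j^2\int\vt_j\ph_j^2\,dy,\qquad B_j^*=\ell^{-2}\kappa_j^2\int\vt_{j^*}\ph_j^2\,dy .
\]
Parts (i) and (ii) of Proposition~\ref{prop:pair} give $B_j\succeq1$ and $0\le B_j^*\le B_j/2$. Define
\begin{align*}
\widehat w_{i,n}&=G_{i,n}F_{i,n},\\
\widehat\zeta_{i,n}&=\zeta_{i,n}+\e_i^{-P}\int\psi_nF_{i,n}\,dy,\\
\widehat\sigma_{i,j}&=\sigma_{i,j}+\frac1{\xi_jB_j}\int\bigl(F_{i,k_j}\ph_j-\widehat w_{i,k_j}H_{k_j}\ph_j\bigr)\,dy .
\end{align*}
We check that $(\widehat\sigma,\widehat\zeta,\widehat w)\in\cB$. By \eqref{Gbound} and \eqref{sizes}, $\widehat w_i$ satisfies \eqref{ball}.

Let $n\le N$ be odd. The function $\cL V_i$ contains only resonant frequencies. Hence \eqref{low}, \eqref{xi}, \eqref{Fi} and \eqref{psi} yield
\[
\int\psi_nF_{i,n}\,dy=-\e^P(\zeta_{i,n}-1)+O_*(\e^{P+3/4}).
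\]
Thus $\widehat\zeta_{i,n}=1+O_*(\e^{3/4})\in[1/2,3/2]$.

The resonant frequencies are distinct, so the coefficient of $\cos k_js$ in $\cL V_i$ is $\xi_jH_{k_j}\ph_j$. By \eqref{quasi} and \eqref{Fi},
\[
\int F_{i,k_j}\ph_j\,dy=-\xi_j(B_j\sigma_j+B_j^*\sigma_{j^*})+O_*(\e^P).
\]
Moreover, $\int\widehat w_{i,k_j}H_{k_j}\ph_j\,dy=O_*(\e^P)$ by \eqref{quasi2} and \eqref{ball}. We infer that
\[
\widehat\sigma_j=-\frac{B_j^*}{B_j}\,\sigma_{j^*}+O_*(\e^{P-1}),
\]
and so $\widehat\sigma$ satisfies \eqref{adm}.

\smallskip
\emph{Step 4. The fixed point.} The map just defined is continuous on $\cB$. Indeed, by \eqref{adm} the coefficient $W$ depends continuously on $\sigma$ in the uniform norm. The same then holds for $\gamma_l$, $\psi_n$ and $\Gamma_h$, and the amplitudes $\xi_h$ depend continuously on $(\sigma,\zeta)$. Since $\omega(n)\to\infty$, coordinatewise convergence under the bound \eqref{ball} implies convergence of each $w_i$ in the unweighted norm $\sum_n\|w_{i,n}\|_{H^1(I_i)}$. By \eqref{sizes}, the series \eqref{defN} converges uniformly on $\cB$. Therefore each $F_{i,n}\in L^2(J_i)$ is a continuous function on $\cB$, and so is each coordinate of the image.

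For fixed $i$ and $n$, the functions $\widehat w_{i,n}$ stay in a bounded subset of $H^2(I_i)$, which is relatively compact in $H^1(I_i)$. By Tychonoff's theorem the range of the map is relatively compact. Its closed convex hull is a compact convex subset of $\cB$ which is mapped into itself. The Schauder--Tychonoff theorem \cite[Theorem V.10.5]{DunSch} provides a fixed point.

At a fixed point the integrals in the definitions of $\widehat\zeta$ and $\widehat\sigma$ vanish. These are conditions (b) and (c) of Proposition~\ref{prop:lin}, and so \eqref{system} holds.

\smallskip
\emph{Step 5. Smoothness and support.} Extend $U$ by zero to $y\ge y_*$ and then evenly in $y$. On $[0,y_*)$ the Fourier coefficients $U_n$ belong to $H^2_{\rm loc}$ and satisfy
\begin{equation}\label{ode}
U_n''=n^2WU_n+\bigl(\cN_W(y,U)\bigr)_n .
\end{equation}
Near $y=0$ we have $U=w_{i_0}$, so that $U_n'(0)=0$.

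By \eqref{sizes} and the growth of $\omega$, for each $l$ the map $y\mapsto U(y,\cdot)$ is continuous with values in $C^l(\TT)$. Its norm on $J_i$ is at most $C_l\e_i^{1/2}$. In particular, $U_n=O(|y-y_*|^2)$ as $y\to y_*$. Since $U_n''$ is bounded, also $U_n'\to0$ as $y\to y_*$. Hence $U_n$ is of class $C^1$ and satisfies \eqref{ode} on all of $[-a,a]$. This means that
\[
U(y,\cdot)=\int_{y_*}^y(y-z)\bigl(-W(z)\partial_{ss}U(z,\cdot)+\cN_W(z,U(z,\cdot))\bigr)\,dz .
\]
The functions $W$ and $p$ are smooth, with bounds independent of $i_0$. An induction on the number of $y$-derivatives now shows that $U$ is smooth and that (iii) holds. As only odd frequencies occur, (i) is proved.

Finally, at the center $x=x_j$ of a well in the $i$-th block, Proposition~\ref{prop:pair} gives
\[
U=\xi_j\bigl(\phi_j(x_j)\cos k_js+O(e^{-D_i})\bigr)+O_*(\e_i^{P-1/2}),\qquad \phi_j(x_j)\ge c .
\]
Since $|\xi_j|\succeq\e_i$, the function $U$ does not vanish at this value of $y$ for $s\in(2\pi/k_j)\ZZ$. Letting $i\to\infty$, we obtain (ii).
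\end{proof}

\section{Damped wave equations and other applications}\label{sec:exa}

\begin{proof}[Proof of Theorem \ref{main}]
We combine Theorem~\ref{thm:red} with Lemma~\ref{lem:red}. For every large $i_0$ we obtain a smooth positive function $\rho(r)$ and a non-zero smooth solution $v(r,\theta-t)$ of \eqref{wave} for the metric $\rho\,(dr^2+d\theta^2)$ on $\RR\times\TT$. Both $\rho-1$ and $v$ vanish for $|r|\ge2^{2-i_0}$, and they tend to zero in $C^\infty$ as $i_0\to\infty$.

Let $\delta,\delta'>0$, and fix pairwise disjoint intervals $A_k\subset(0,\delta/2)$, $k\in\NN$. By taking $i_0=i_0(k)$ large and translating in $r$, we get pairs $(\rho_k,v_k)$ such that $\rho_k-1$ and $v_k$ have compact support in the interior of $A_k$ and
\begin{equation}\label{summable}
\|\rho_k-1\|_{C^k}+\|v_k\|_{C^k}\le\delta'2^{-k}.
\end{equation}
Then $\rho=1+\sum_k(\rho_k-1)$ is smooth and positive. Each $u_k=v_k(r,\theta-t)$ solves \eqref{wave} for the metric $\rho\,(dr^2+d\theta^2)$.

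Let $(\Sigma,g_\Sigma)$ be a closed Riemannian manifold of dimension $d-2$, or a point if $d=2$. As functions independent of the last variable, the $u_k$ also solve \eqref{wave} on $(-\delta,\delta)\times\TT\times\Sigma$ with the metric $\rho\,(dr^2+d\theta^2)+g_\Sigma$. Taking $\Sigma=\TT^{d-2}$ and $\delta'$ small proves the assertion on the torus.

In general, we take the sphere $\Sigma=S^{d-2}$ if $d\ge3$. The manifold $(-\delta,\delta)\times\TT\times\Sigma$ embeds into $\RR^d$ as an open set, and hence also as a relatively compact open subset of $\cO$. We join its metric to any given metric on $\cM$ by a partition of unity, without changing it for $|r|\le3\delta/4$. Then we extend the $u_k$ by zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main0}]
Apply Theorem~\ref{main} with $f(u)=u+u^3$ and with an open set $\cO$ in the interior of $\cM$ on which $b$ vanishes. Then $b\,\partial_tu_k=0$, so that $u_k$ solves \eqref{damped}. Its energy is constant and positive.
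\end{proof}

We finish with some further consequences.

\begin{example}
Consider the solution given by Theorem~\ref{thm:red} and Lemma~\ref{lem:red} for $f(u)=u^3$. Here $r=y$, and $\{r=y_*\}$ is a timelike hypersurface in space-time. The solution vanishes on one side of it, and its support contains the whole hypersurface. So the theorem of Tataru, Robbiano--Zuily and H\"ormander has no analogue for the cubic wave equation with a smooth time-independent metric. This remains so if one admits only solutions which are smooth, global in time, and compactly supported in space.
\end{example}

\begin{example}
In the setting of Theorem~\ref{main0}, the solutions $u_k$ have disjoint supports. By \eqref{summable}, the sum $\sum_ku_k(t+t_k,\cdot)$ is a smooth solution of \eqref{damped} for every choice of the phases $t_k$. The corresponding states form a compact invariant set which is homeomorphic to $\TT^\NN$. Every neighborhood of zero in the energy space contains such a set, since we may omit finitely many terms. In particular, if the equation has a global attractor, then this attractor is infinite-dimensional.
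\end{example}

\begin{example}
Let $\cM=\RR^d$ and let $\cO$ be a ball. Theorem~\ref{main} yields a smooth metric, Euclidean outside $\cO$, for which \eqref{wave} has arbitrarily small smooth compactly supported solutions whose local energy is constant. This applies to $f(u)=u^P$ for every odd $P\ge3$. Thus stable trapping can prevent dispersion of small solutions for all of these defocusing powers. By contrast, the local energy of smooth compactly supported linear waves decays for compactly supported perturbations of the Euclidean metric, see \cite{Burq}.
\end{example}

\begin{example}
In Theorem~\ref{main0}, replace $b\,\partial_tu$ by an arbitrary feedback term. It may be nonlinear, time-dependent or nonlocal. Suppose only that it is computed from the restriction of the solution to $\cM\setminus\cO$, and that it vanishes when this restriction does. Then the $u_k$ still solve the closed-loop equation. So the cubic equation cannot be stabilized, even locally, by any feedback of this kind. This complements the results in \cite{MST} on non-stabilizability by compact feedback. There the obstruction comes from the linear part, whereas here the linearization is stabilizable.
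\end{example}

\begin{remark}
Our metric is constructed together with the solutions, and it is not real analytic. We make no claim about analytic metrics, such as the flat torus, the round sphere, or Euclidean domains. Nor do we treat nonlinearities which are not odd.
\end{remark}

\section{Appendix}\label{sec:app}

We first recall the basic facts on Jost solutions. Let $1\le\nu\le P$, and let $q\in L^1(\RR)$ be real with $\|q\|_{L^1}\le6$. The equation $\phi''=\nu^2(1+q)\phi$ has a unique solution $j_+=e^{-\nu x}m_+$ with $m_+\to1$ as $x\to\infty$. It is determined by the Volterra equation
\begin{equation}\label{volterra}
m_+(x)=1+\frac\nu2\int_x^\infty\bigl(1-e^{-2\nu(t-x)}\bigr)q(t)m_+(t)\,dt .
\end{equation}
By Gronwall's inequality, $|m_+|+|m_+'|\le C$, and $m_+$ depends on $q\in L^1$ in a Lipschitz way, uniformly in $x$. The solution $j_-=e^{\nu x}m_-$, with $m_-\to1$ as $x\to-\infty$, has the same properties. The number
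\[
A(\nu,q)=\lim_{x\to-\infty}m_+(x)=1+\frac\nu2\int qm_+
\]
depends continuously on $(\nu,q)$ and does not change when $q$ is translated. It equals $(j_+j_-'-j_+'j_-)/(2\nu)$. Hence it vanishes if and only if the equation has a non-zero solution in $L^2(\RR)$. Differentiating the Wronskian of $j_+(\cdot\,;q+\tilde q)$ and $j_-(\cdot\,;q)$, we obtain
\begin{equation}\label{variation}
A(\nu,q+\tilde q)-A(\nu,q)=\frac\nu2\int\tilde q\;j_+(\cdot\,;q+\tilde q)\,j_-(\cdot\,;q)\,dx .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:pair}]
Let $|\tau_1|,|\tau_2|\le e^{-R}$. Put $q_j=q_{\kappa_j,\tau_j}(\cdot-x_j)$ and $q=q_1+q_2$. Then $q_j$ is supported in $[x_j-2R,x_j+2R]$. All estimates below are uniform in $\tau_1$ and $\tau_2$, and $o(1)$ refers to $i\to\infty$.

We start with $\nu=\kappa_1$. For the untruncated well $q_*=-4\sech^2(3\nu x)$ we have $A(\nu,q_*)=0$, and both Jost solutions are equal to
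\[
\phi_*(x)=(2\cosh3\nu x)^{-1/3}.
\]
The truncation changes $q_*$ by $O(e^{-6R})$ in $L^1$. So \eqref{variation} yields
\begin{equation}\label{A1}
A(\nu,q_1)=\tau_1\,\frac\nu2\int\vt(\nu x)\phi_*(x)^2\,dx+O(e^{-2R}),
\end{equation}
where the coefficient of $\tau_1$ is at least $c$.

Next, $A_2:=A(\nu,q_2)$ converges to $A(1,-4\sech^2(3(P-1)x))$ as $i\to\infty$. This limit corresponds to the operator $T_\mu$ with $\mu=1/(3(P-1))$, and it is non-zero by Lemma~\ref{lem:gap}. Hence $c\le|A_2|\le C$.

By \eqref{volterra},
\begin{equation}\label{between}
m_+(x;q_2)=A_2+O\bigl(e^{-2\nu(D-2R-x)}\bigr),\qquad x\le D-2R .
\end{equation}
We have $m_+(x;q)=m_+(x;q_2)$ for $x\ge2R$. For $x\le2R$,
\[
m_+(x;q)=m_+(x;q_2)+\frac\nu2\int_x^{2R}\bigl(1-e^{-2\nu(t-x)}\bigr)q_1(t)m_+(t;q)\,dt .
\]
The first term on the right is $A_2+O(e^{-D})$. By linearity and Gronwall's inequality,
\begin{equation}\label{near}
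m_+(x;q)=A_2\,m_+(x;q_1)+O(e^{-D}),\qquad x\le2R .
\end{equation}
Letting $x\to-\infty$, we get $A(\nu,q)/A_2=A(\nu,q_1)+O(e^{-D})$. In view of \eqref{A1}, the continuous function
\[
(\tau_1,\tau_2)\mapsto A(\kappa_1,q)/A(\kappa_1,q_2)
\]
is positive for $\tau_1=e^{-R}$ and negative for $\tau_1=-e^{-R}$.

After the reflection $x\mapsto D-x$, the same argument applies to $\nu=\kappa_2$. Now the other well corresponds in the limit to $\mu=(P-1)/3$, which is again covered by Lemma~\ref{lem:gap}. So $A(\kappa_2,q)/A(\kappa_2,q_1)$ has the sign of $\tau_2$ for $\tau_2=\pm e^{-R}$. By the Poincar\'e--Miranda theorem \cite{Kulpa}, there is a point $(\tau_1,\tau_2)$ of the square at which
\[
A(\kappa_1,q)=A(\kappa_2,q)=0 .
\]

We fix this point, return to $\nu=\kappa_1$, and put $\phi_1=j_+(\cdot\,;q)/A_2$. Then (i) holds for $x\ge0$. By \eqref{near}, $\phi_1=\phi_*+o(1)$ on $[-2,2]$. By \eqref{between}, $\phi_1=(1+o(1))e^{-\nu x}$ on $[3R,D-3R]$. This gives (ii). Since $A(\nu,q)=0$, the function $\phi_1$ is a multiple of $j_-(\cdot\,;q)$. As
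\[
j_-(0;q)=j_-(0;q_1)=\phi_*(0)+o(1),
\]
the factor is $1+o(1)$. Hence (i) also holds for $x\le0$. The function $\phi_2$ is obtained symmetrically.

It remains to prove (iii). By the assumptions on $\kappa_1$ and $\kappa_2$, the function
\[
\exp\bigl(-(P-1)\kappa_1|x|-\kappa_2|x-D|\bigr)
\]
is comparable to $e^{-(P-1)D}$ on $[0,D]$, and it decays exponentially outside this interval. By (i) and (ii), the integral of $\varpi\phi_1^{P-1}\phi_2$ over $[3R,D-3R]$ thus lies between $cC_0^{-1}De^{-(P-1)D}$ and $CC_0De^{-(P-1)D}$. The integral of its modulus over the complement is at most $CC_0Re^{-(P-1)D}$. Since $R/D\to0$, the assertion follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} S. Alinhac and M.S. Baouendi, \emph{A non uniqueness result for operators of principal type}, Math. Z. \textbf{220} (1995), 561--568.

\bibitem{BLR} C. Bardos, G. Lebeau, and J. Rauch, \emph{Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary}, SIAM J. Control Optim. \textbf{30} (1992), 1024--1065.

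\bibitem{Burq} N. Burq, \emph{D\'ecroissance de l'\'energie locale de l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel}, Acta Math. \textbf{180} (1998), 1--29.

\bibitem{CZ} C. Castro and E. Zuazua, \emph{Concentration and lack of observability of waves in highly heterogeneous media}, Arch. Ration. Mech. Anal. \textbf{164} (2002), 39--72.

\bibitem{CJS} F. Colombini, E. Jannelli, and S. Spagnolo, \emph{Non-uniqueness in hyperbolic Cauchy problems}, Ann. of Math. (2) \textbf{126} (1987), 495--524.

\bibitem{DLZ} B. Dehman, G. Lebeau, and E. Zuazua, \emph{Stabilization and control for the subcritical semilinear wave equation}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{36} (2003), 525--551.

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi, Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. (2) \textbf{170} (2009), 1417--1436.

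\bibitem{DunSch} N. Dunford and J.T. Schwartz, \emph{Linear Operators, Part I}, Interscience, New York, 1958.

\bibitem{GTZ} T. Gallay, B. Texier, and K. Zumbrun, \emph{On nonlinear stabilization of linearly unstable maps}, J. Nonlinear Sci. \textbf{27} (2017), 1641--1666.

\bibitem{Haraux} A. Haraux, \emph{Stabilization of trajectories for some weakly damped hyperbolic equations}, J. Differential Equations \textbf{59} (1985), 145--154.

\bibitem{Hormander} L. H\"ormander, \emph{On the uniqueness of the Cauchy problem under partial analyticity assumptions}, in: Geometrical Optics and Related Topics, Birkh\"auser, Boston, 1997, 179--219.

\bibitem{JL} R. Joly and C. Laurent, \emph{Stabilization for the semilinear wave equation with geometric control condition}, Anal. PDE \textbf{6} (2013), 1089--1119.

\bibitem{JL1} R. Joly and C. Laurent, \emph{Decay of semilinear damped wave equations: cases without geometric control condition}, Ann. H. Lebesgue \textbf{3} (2020), 1241--1289.

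\bibitem{Kulpa} W. Kulpa, \emph{The Poincar\'e--Miranda theorem}, Amer. Math. Monthly \textbf{104} (1997), 545--550.

\bibitem{Kumano} H. Kumano-go, \emph{On an example of non-uniqueness of solutions of the Cauchy problem for the wave equation}, Proc. Japan Acad. \textbf{39} (1963), 578--582.

\bibitem{LL} L.D. Landau and E.M. Lifshitz, \emph{Quantum Mechanics: Non-relativistic Theory}, 3rd ed., Pergamon Press, Oxford, 1977.

\bibitem{LaLo} C. Laurent and C. Loyola, \emph{Global propagation of analyticity and unique continuation for semilinear waves}, preprint, 2024.

\bibitem{Lebeau} G. Lebeau, \emph{\'Equation des ondes amorties}, in: Algebraic and Geometric Methods in Mathematical Physics, Kluwer, Dordrecht, 1996, 73--109.

\bibitem{Metivier} G. M\'etivier, \emph{Counterexamples to Holmgren's uniqueness for analytic non linear Cauchy problems}, Invent. Math. \textbf{112} (1993), 217--222.

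\bibitem{MST} V. M\"uller, R. Schnaubelt, and Y. Tomilov, \emph{On growth and instability for semilinear evolution equations: an abstract approach}, arXiv preprint, 2022.

\bibitem{Plis} A. Pli\'s, \emph{A smooth linear elliptic differential equation without any solution in a sphere}, Comm. Pure Appl. Math. \textbf{14} (1961), 599--617.

\bibitem{Rabinowitz} P.H. Rabinowitz, \emph{Free vibrations for a semilinear wave equation}, Comm. Pure Appl. Math. \textbf{31} (1978), 31--68.

\bibitem{RZ} L. Robbiano and C. Zuily, \emph{Uniqueness in the Cauchy problem for operators with partially holomorphic coefficients}, Invent. Math. \textbf{131} (1998), 493--539.

\bibitem{RS} H.M. Rodrigues and J. Sol\`a-Morales, \emph{An example on Lyapunov stability and linearization}, J. Differential Equations \textbf{269} (2020), 1349--1359.

\bibitem{Tataru} D. Tataru, \emph{Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem}, Comm. Partial Differential Equations \textbf{20} (1995), 855--884.

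\bibitem{Zuazua} E. Zuazua, \emph{Exponential decay for the semilinear wave equation with locally distributed damping}, Comm. Partial Differential Equations \textbf{15} (1990), 205--235.

\end{thebibliography}

\end{document}
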